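\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{prop}[subsection]{Proposition}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{mainthm}{Theorem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\QI}{QI}
\DeclareMathOperator{\Lk}{Lk}

\title[Quasi-isometries of Artin Groups]{Quasi-isometries of Artin Groups of Spherical Type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Artin groups, quasi-isometric rigidity, Burau representation}
\subjclass{Primary 20F36; Secondary 20F65, 20E42}

\begin{document}

\begin{abstract}
We prove that every quasi-isometry from a finitely generated group to the central quotient of an irreducible Artin group of spherical type is at bounded distance from a virtual isomorphism, provided that the rank is at least $3$ and the type is not $H_3$. This was known in types $A_n$, $B_n$ and $D_4$, where the quotient is commensurable with a mapping class group. It is new in types $D_n$ for $n\ge5$, $E_6$, $E_7$, $E_8$, $F_4$ and $H_4$. It follows that two irreducible Artin groups of spherical type are quasi-isometric only if they are commensurable.
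\end{abstract}

\maketitle

\section{Introduction}

Let $(W,S)$ be a finite irreducible Coxeter system of rank $n$, and let $A$ be its Artin group. The center $Z$ of $A$ is infinite cyclic, and $A$ is commensurable with $\bar A\times Z$, where $\bar A=A/Z$. The problem of quasi-isometric rigidity asks for the quasi-isometries of $\bar A$ and for the groups quasi-isometric to $\bar A$.

For $n=2$, the group $\bar A$ is virtually free and has uncountably many classes of quasi-isometries. In types $A_n$ and $B_n$ with $n\ge3$, and in type $D_4$, it is commensurable with a mapping class group \cite{cc}, \cite{lp}. There the problem is solved by the theorem of Behrstock--Kleiner--Minsky--Mosher \cite{bkmm} and Hamenst\"adt \cite{ha}. To our knowledge, no other case has been settled. The rigidity results in the literature for the remaining types are algebraic. Castel--Paris \cite{cap} and Paris--Soroko \cite{ps} found the automorphisms in type $D_n$. Cumplido--Paris \cite{cup} and Soroko \cite{so} decided most of the possible commensurabilities. Quasi-isometries of two-dimensional Artin groups were studied by Huang--Osajda \cite{ho}.

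Our main result solves the problem in all the remaining types but one.

\begin{mainthm}\label{thm:main}
Suppose that $n\ge3$ and that $A$ is not of type $H_3$. Let $G$ be a finitely generated group and $f:G\to\bar A$ a quasi-isometry. Then there are a subgroup $G_0$ of finite index in $G$ and a homomorphism $\theta:G_0\to\bar A$, with finite kernel and image of finite index, such that $\theta$ is at bounded distance from $f|_{G_0}$.
\end{mainthm}

In particular, the quasi-isometry group of $\bar A$ is its abstract commensurator. For $A$ itself we obtain the following.

\begin{mainthm}\label{thm:center}
Let $A$ be as in Theorem \ref{thm:main}. A finitely generated group quasi-isometric to $A$ has a subgroup of finite index which maps to $\bar A$ with two-ended kernel and image of finite index. Moreover, two irreducible Artin groups of spherical type, of any types, are quasi-isometric if and only if they are commensurable.
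\end{mainthm}

We do not prove Theorem \ref{thm:main} in type $H_3$. Remark \ref{rem:h3} says which step is missing.

Part of the proof shares its local-to-global pattern with the work of McCarthy and Vautaw on automorphisms of Torelli groups \cite{mv}. They start from a recognition of twists in terms of abelian subgroups, and prove rigidity on two-holed tori. They then identify a curve which cannot be seen directly as the only curve common to two subsurfaces already under control, and spread this control along chains of small moves. Similar steps appear in Section \ref{sec:curves}. The part of the two-holed torus is played by a parabolic subgroup of rank three. In types $A_3$ and $B_3$ its curve graph is that of the five-holed sphere, which is also that of the two-holed torus.

The new work lies in the first step, since we have neither a surface nor a homomorphism. The Burau representation immerses the dual Garside complex of $A$ in a Euclidean building of the same dimension. This forces top-dimensional quasiflats to be finite unions of sectors (Section \ref{sec:sectors}). It then allows us to show that the image of a standard flat cannot follow a standard flat for a long time and then leave it (Section \ref{sec:persist}).

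Several ideas are borrowed. Quasiflats in buildings were analyzed by Kleiner--Leeb \cite{kl} and Eskin--Farb \cite{ef}. The use of supports of top-dimensional cycles is due to Bestvina--Kleiner--Sageev \cite{bks}; see also \cite{hu}. The link between Burau matrices and the dual Garside structure appears in \cite{ci} and \cite{bq}. Enlarging a finite set of curves by uniquely determined curves is the method of Aramayona--Leininger \cite{al}.

\section{Preliminaries}

From now on $n\ge3$ and $d=n-1$. We write $\ell:A\to\Z$ for the exponent sum and $C(\cdot)$ for centralizers in $A$. The group $A$ is torsion free. It is biautomatic \cite{ch}, so its finitely generated abelian subgroups are undistorted \cite{gs}.

For $T\subset S$, let $A_T$ and $W_T$ be the subgroups generated by $T$. The conjugates of the $A_T$ are the \emph{parabolic subgroups}. Two subsets of $S$ are \emph{separated} if they are disjoint and no edge of the Coxeter graph joins them. For connected $T$, let $k_T$ be the Coxeter number and $z_T=\Delta_T^2$ the full twist. Note that $k_T<k_U$ when $T\subsetneq U$. We use the following results of \cite{cggw} and \cite{go}.

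\begin{prop}\label{prop:parabolic}
\begin{enumerate}
\item Each element of $A$ lies in a unique smallest parabolic subgroup, its parabolic closure.
\item A parabolic subgroup contained in $A_T$ is a parabolic subgroup of $A_T$.
\item For connected $T$ and $m\ne0$, $C(z_T^m)$ is the normalizer of $A_T$. In particular $C(z_T^m)=C(z_T)$, and $C(s^2)=C(s)$ for $s\in S$.
\item The elements $z_T$ and $z_U$ commute if and only if $T$ and $U$ are nested or separated.
\end{enumerate}
\end{prop}

An element $g$ of the \emph{pure} group $\ker(A\to W)$ has a linking number $\lambda_r(g)$ for each reflection $r$. These homomorphisms are permuted by conjugation, through the action of $W$. We have $\lambda_r(z_T)=1$ for $r\in W_T$. Also $\lambda_r(g)=0$ if $g$ lies in a parabolic subgroup whose image in $W$ does not contain $r$.

Let $W$ act on $\R^n$, with all roots of square length $2$. Let $\delta=s_1\cdots s_n\in A$, and let $c$ be its image in $W$. Order $W$ by reflection length, and put $\Mov(w)=\operatorname{im}(w-1)$. The next proposition collects results of Bessis \cite{be} and Brady--Watt \cite{bw}.

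\begin{prop}\label{prop:dual}
\begin{enumerate}
\item A reflection lies below $w$ if and only if its root lies in $\Mov(w)$. The dimension of $\Mov(w)$ is the length of $w$, and $\Mov$ is injective on $[1,c]$.
\item The group $A$ is presented by generators $a_r$, one for each reflection $r$, and relations $a_ra_{r'}=a_{rr'r}a_r$ for $r\ne r'$ with $rr'\le c$. These generators, the atoms, include $S$.
\item Write $x\preceq y$ if $x^{-1}y$ is a product of atoms. This is a lattice order, invariant under left multiplication and under right multiplication by $\delta$. Every element lies between two powers of $\delta$, and $[1,\delta]$ maps isomorphically onto $[1,c]$.
\end{enumerate}
\end{prop}

Let $X$ be the complex whose vertices are the cosets $x\langle\delta\rangle$ and whose simplices come from the chains $x_0\prec\dots\prec x_j\prec x_0\delta$. It is locally finite, of dimension $d$, and contractible \cite{cmw}. The group $\bar A$ acts properly and cocompactly on $X$. We call the $d$-simplices \emph{chambers}. Distances between subsets of $A$ are always measured between their images in $X$. A bounded subset of $A$ has only finitely many elements of a given exponent sum.

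We now recall the Burau representation. Put $E(u,v)=((1-c)^{-1}u,v)$, so that $E(u,v)+E(v,u)=(u,v)$. For a root $\beta$, the vector $(1-c)^{-1}\beta$ is fixed by $r_\beta c$. Hence $E(\beta,\gamma)=0$ whenever $r_\beta\neq r_\gamma$ and $r_\beta r_\gamma\le c$. On $\R[q^{\pm1}]^n$ define
\[
H(u,v)=qE(\bar u,v)+E(v,\bar u),\qquad \tau_\beta(v)=v-H(\beta,v)\beta,
\]
where the bar replaces $q$ by $q^{-1}$. The map $\tau_\beta$ preserves $H$ and has determinant $-q$. If $E(\beta,\gamma)=0$, then $\tau_\beta\gamma=r_\beta\gamma$. So $\rho(a_{r_\beta})=\tau_\beta$ defines a representation of $A$.

The form $E$ is triangular in the basis of simple roots, and the usual computation of a Coxeter element gives $\rho(\delta)=qc$. In the same way, $\rho(z_T)$ is the scalar $q^{k_T}$ on the span $V_T$ of the simple roots of $T$. It is the identity on the $H$-orthogonal complement of $V_T$.

Let $K=\R((q^{-1}))$ and $\oo=\R[[q^{-1}]]$. Let $\BB$ be the Euclidean building of homothety classes of $\oo$-lattices in $K^n$. It has dimension $d$. For $x\in A$ put $\Lambda(x)=\rho(x)\oo^n$.

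\begin{prop}\label{prop:immersion}
If $x\prec y$, then $\Lambda(x)\subsetneq\Lambda(y)$. The induced map $\Lambda:X\to\BB$ is simplicial, equivariant, and injective on the star of each vertex.
\end{prop}

\begin{proof}
The entries of $\tau_\beta^{-1}$ lie in $\oo$, and $\tau_\beta\oo^n=\oo^n+q\oo\beta$. So $\Lambda$ preserves the order, and $\Lambda(y)/\Lambda(x)$ has length $\ell(x^{-1}y)$ when $x\preceq y$. If $1\preceq w\preceq\delta$, then $\Lambda(w)$ contains $\oo^n+q\oo\Mov(w)$. Comparing lengths gives equality. Now use Proposition \ref{prop:dual}(1).
\end{proof}

A \emph{cycle} is a locally finite $d$-cycle of $X$ with coefficients in $\Z/2$. We identify it with the union of its chambers. It is \emph{tame} if it has $O(R^d)$ chambers in the ball of radius $R$. Quasi-isometries of $X$ are taken to be maps of its vertex set. An \emph{$L$-quasi-isometry} is one whose constants are all at most $L$.

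\begin{prop}\label{prop:cycles}
\begin{enumerate}
\item The group $\QI(X)$ acts linearly on cycles. If $h$ is an $L$-quasi-isometry, the Hausdorff distance between $h_*\Sigma$ and $h(\Sigma)$ is bounded in terms of $L$. If $L$-quasi-isometries $h_i$ converge pointwise to $h$, then $h_{i*}\Sigma$ converges to $h_*\Sigma$.
\item A quasi-isometrically embedded copy of $\Z^d$ in $X$ has exactly one nonzero cycle lying in a bounded neighborhood of it.
\end{enumerate}
\end{prop}

\begin{proof}
As $X$ is uniformly contractible, $h$ extends to a chain map. We may arrange that the image of a simplex depends only on the images of its vertices, and lies uniformly close to them. Maps at bounded distance give boundedly chain homotopic extensions. They agree on cycles because $X$ has no $(d+1)$-simplices. This gives (1), the Hausdorff bound being obtained by using a quasi-inverse as well. In the same way, the embedding in (2) and a coarse retraction onto it identify the cycles in question with $H^{\mathrm{lf}}_d(\R^d;\Z/2)=\Z/2$.
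\end{proof}

\section{Cycles and sectors}\label{sec:sectors}

This section describes tame cycles, and shows that a quasi-isometry permutes certain cones at infinity.

A basis $e_1,\dots,e_n$ of $K^n$ gives an apartment of $\BB$, with vertices $\Lambda_v=\bigoplus q^{v_i}\oo e_i$ for $v\in\Z^n$. The inequalities $v_1\ge\dots\ge v_n$ define a sector in it. A \emph{flat}, \emph{half-flat} or \emph{sector} of $X$ is a lift under $\Lambda$ of an apartment, half-apartment or sector of $\BB$. Such lifts are isometrically embedded. By Proposition \ref{prop:immersion}, two lifts of a connected subcomplex which agree at one vertex are equal.

We parametrize a sector of $X$ by the elements $x_v\in A$ with $\Lambda(x_v)=\Lambda_v$. Then $x_{v+\one}=x_v\delta$, where $\one=(1,\dots,1)$. If $v\le v'$, then $v$ and $v'$ are joined by unit steps in the sector, so $x_v\preceq x_{v'}$. Since $\Lambda$ is strictly monotone, meets and joins of the $x_v$ are computed coordinatewise.

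\begin{prop}\label{prop:sectors}
A nonzero tame cycle $\Sigma$ is at finite Hausdorff distance from a finite union of sectors contained in $\Sigma$.
\end{prop}

\begin{proof}
Retract $\BB$ onto an apartment, centered at a chamber $a_0$ of that apartment. Composing with $\Lambda$, each chamber of $X$ lies over a chamber $a$ of the apartment. Let $N(a)$ be the number of chambers of $\Sigma$ over $a$. Say that $a'$ is \emph{beyond} $a$ if some minimal gallery from $a_0$ to $a'$ passes through $a$.

Suppose that $a'$ is adjacent to $a$ and beyond it. A codimension one simplex of $\BB$ over their common face lies in exactly one chamber over $a$, and its other chambers lie over $a'$. Now $\Lambda$ is locally injective and $\Sigma$ is a cycle. So each chamber of $\Sigma$ over $a$ has a neighbor in $\Sigma$ over $a'$, and different chambers have different neighbors.

Thus any $m$ chambers of $\Sigma$ over $a$ can be continued, by galleries in $\Sigma$, to $m$ distinct chambers over any $a'$ beyond $a$. The chambers beyond $a$ include a sector. So $\Sigma$ has at least $\varepsilon mR^d$ chambers in the ball of radius $R$ for large $R$, where $\varepsilon>0$ does not depend on $a$ or $m$. As $\Sigma$ is tame, $N$ is bounded. It is also nondecreasing as we pass beyond a chamber.

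Divide the apartment into $n!$ sectors at a vertex of $a_0$. On each of them $N$ attains its maximum, and so is constant on a subsector $D$. Over adjacent chambers of $D$, adjacency is then a bijection between the chambers of $\Sigma$. These bijections have trivial holonomy around a face of codimension two. Indeed, a residue of $\BB$ has only one chamber nearest to $a_0$, and $\Lambda$ is locally injective.

So the chambers of $\Sigma$ over $D$ form finitely many copies of $D$. The retraction does not increase distances, so each copy is mapped isometrically into $\BB$ and is a sector. Finally, every chamber of the apartment has a chamber of some $D$ beyond it at bounded distance. Hence every chamber of $\Sigma$ is at bounded distance from one of these sectors.
\end{proof}

Let $X_\infty$ be an asymptotic cone of $X$ with a constant base point, and write $Y_\infty$ for the limit of a subset $Y$. The limit of a sector is a simplicial cone of dimension $d$, which we call a \emph{Weyl cone}. Its faces of dimension $d-1$ are \emph{panels}.

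\begin{prop}\label{prop:faces}
Let $Q=(x_v)$ and $Q'=(x'_v)$ be sectors. Suppose that $Q'_\infty$ contains a point in the relative interior of a face of $Q_\infty$. Then this face is also a face of $Q'_\infty$, and the distance from $x_v$ to $x'_v$ is bounded as $v$ ranges over the face.
\end{prop}

\begin{proof}
Choose $D$ with $x'_0\delta^{-D}\preceq x_0\preceq x'_0\delta^D$. The common point gives pairs $v,v'$ with $x'_{v'}\delta^{-\epsilon}\preceq x_v\preceq x'_{v'}\delta^\epsilon$. Here each gap $v_j-v_{j+1}$ that is positive on the face tends to infinity faster than $\epsilon$. Comparing elementary divisors gives $|v_i-v'_i|\le\epsilon+D$ for all $i$.

Fix such a gap. Let $\one_j$ be the vector with $j$ ones followed by zeros, and let $m\ge0$. Take $a$ in the middle of the gap, and put
\[
\Phi(y,x)=(y\delta^{-a}\vee x)\wedge x\delta^m .
\]
This is monotone in both variables and commutes with right multiplication by $\delta$. Far enough along the sequence,
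\[
\Phi(x_v,x_0)=x_{m\one_j}\qquad\text{and}\qquad\Phi(x'_{v'}\delta^{\pm(\epsilon-D)},x'_0)=x'_{m\one_j}.
\]
Hence $x'_{m\one_j}\delta^{-D}\preceq x_{m\one_j}\preceq x'_{m\one_j}\delta^D$. Modulo $\one$, every vertex of the face is a join of vectors $m\one_j$ of this kind. So the same inequalities hold on the whole face.
\end{proof}

We shall often combine this with a standard fact: a set lying within bounded distance of each of finitely many subgroups lies within bounded distance of their intersection.

Let $\KK$ be the union of the $\Sigma_\infty$ over all tame cycles $\Sigma$. It is a union of Weyl cones meeting along faces. A panel is \emph{thin} if it lies in exactly two Weyl cones of $\KK$, and \emph{thick} if it lies in more. A \emph{cell} is the union of an equivalence class of closed Weyl cones of $\KK$, for the relation generated by sharing a thin panel.

\begin{prop}\label{prop:cells}
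A quasi-isometry $h$ induces a bi-Lipschitz map $h_\infty$ which satisfies $h_\infty(\Sigma_\infty)=(h_*\Sigma)_\infty$ and permutes the cells.
\end{prop}

\begin{proof}
The first assertion follows from Proposition \ref{prop:cycles}. Call a point of $\KK$ regular if it has a neighborhood homeomorphic to $\R^d$ in every sufficiently large finite union of sets $\Sigma_\infty$. This property is preserved by $h_\infty$. Interior points of Weyl cones are regular, and interior points of a panel are regular exactly when the panel is thin. The Weyl cones around any regular point are connected through thin panels, because a set of codimension two does not separate $\R^d$. So two Weyl cones belong to the same cell if and only if their interiors are joined, in some finite union, by a path of regular points.
\end{proof}

\section{Periodic flats}

Here we relate the cells to abelian subgroups. Call a subgroup \emph{full} if it is isomorphic to $\Z^n$ and meets $Z$ nontrivially. Since $X$ is contractible of dimension $d$, no abelian subgroup meeting $Z$ nontrivially has larger rank.

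\begin{prop}\label{prop:flat}
A full subgroup $B$ acts cocompactly on a unique flat $F$, and has finite index in $C(B)$. The group $\rho(B)$ is diagonal in the basis of $K^n$ corresponding to $F$. An element $b\in B$ translates $F$ by the vector of the degrees of its eigenvalues, and this vector is nonzero if $b\ne1$.
\end{prop}

\begin{proof}
Let $F$ be the nonzero cycle near $B$ given by Proposition \ref{prop:cycles}(2). It is tame, and it is invariant under $C(B)$ by uniqueness. Since the action is proper, $B$ has finite index in $C(B)$.

By Proposition \ref{prop:sectors}, $F$ contains a sector. Translate larger and larger balls of this sector back to a compact set by elements of $B$, and pass to a limit. We obtain a flat contained in $F$. By uniqueness it equals $F$.

A subgroup of finite index in $B$ acts by translations, so it is diagonal. Its $n$ characters have different degrees, so $B$ is diagonal too. An element with zero degrees fixes a vertex of $X$. It therefore has a central power, and so is trivial.
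\end{proof}

We call these degrees the \emph{slopes} of $b$. The faces of $F_\infty$ are cut out by equalities between slopes.

\begin{prop}\label{prop:faithful}
Let $M$ be a subgroup of rank $n-1$ in a full subgroup, with $M\cap Z\neq1$. If $g\in C(M)$ and $\rho(g)$ is unipotent, then $g=1$.
\end{prop}

\begin{proof}
Either $\langle M,g\rangle$ is full or a power of $g$ lies in $M$. In both cases a power of $g$ lies in a full subgroup and has zero slopes.
\end{proof}

The next proof uses the local finiteness of $X$ together with the fact that the residue field of $K$ is $\R$.

\begin{prop}\label{prop:translate}
Let $B$ be full, with flat $F$. Suppose that $b\in B$ points into the relative interior of a face of $F_\infty$ which is also a face of the limit of a sector $(y_v)$. Let $t$ be the vector of slopes of $b$, in decreasing order. Then there is $N>0$ such that $b^Ny_v=y_{v+Nt}$ on a subsector.
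\end{prop}

\begin{proof}
Write $\rho(b)=\tau u$, where $\tau$ is diagonal with entries powers of $q$ and $u$ is diagonal with entries in $\oo^\times$. The flag at infinity of the sector $(\Lambda(y_v))$ refines the flag formed by the sums of the eigenspaces of $\tau$, taken in order of decreasing slope. It therefore has an adapted basis of eigenvectors of $\tau$. Sectors of $\BB$ with the same flag share a subsector. So we may assume that $\Lambda(y_{v+t})=\tau\Lambda(y_v)$ for all $v$.

Fix $v$. By Proposition \ref{prop:faces}, the elements $b^{-m}y_{v+mt}$, $m\ge0$, form a bounded set. They have the same exponent sum, so there are finitely many of them. Their lattices are the $u^{-m}\Lambda(y_v)$. Hence a power of $u$ fixes $\Lambda(y_v)$.

Let $\Lambda_0$ be a lattice of the apartment $\Lambda(F)$. The map $u^2$ acts with positive eigenvalues on each of the real vector spaces $q^j\Lambda_0/q^{-j}\Lambda_0$. There it is a polynomial in any of its powers. So $u^2$ fixes $\Lambda(y_v)$, for every $v$.

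The maps $v\mapsto b^{-2m}y_{v+2mt}$ are therefore lifts of one sector of $\BB$. Two of them agree at $v=0$, and hence everywhere.
\end{proof}

Suppose that $g\in A$ preserves the Weyl cone of a sector $(y_v)$. By Proposition \ref{prop:faces}, $g$ fixes this cone pointwise, and $y_v^{-1}gy_v$ takes finitely many values. So the sector lies within bounded distance of $C(g)$. Moreover, $g$ preserves the other Weyl cone on each thin panel of this cone. So if the cone lies in $\KK$, then $g$ fixes its whole cell. We say that a subgroup \emph{virtually fixes} a cell if one of its subgroups of finite index fixes the cell.

\begin{prop}\label{prop:fix}
Let $B$ be full, with flat $F$. Let $\phi$ be a face of $F_\infty$, and let $M$ consist of the elements of $B$ whose directions lie in the span of $\phi$.
\begin{enumerate}
\item Every cell containing $\phi$ is virtually fixed by $M$.
\item A cell virtually fixed by $B$ lies in $F_\infty$.
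\item Suppose that $\phi$ is a panel, and that $C(M_0)$ lies within bounded distance of $F$ for every $M_0$ of finite index in $M$. Then $\phi$ is thin.
\end{enumerate}
\end{prop}

\begin{proof}
Up to finite index, $M$ is generated by a central element and finitely many elements pointing into the interior of $\phi$. So (1) follows from Proposition \ref{prop:translate}. In (2) and (3), the sectors in question lie within bounded distance of a centralizer which lies within bounded distance of $F$.
\end{proof}

\section{Standard flats}

We now determine the cells in and around the flats given by parabolic subgroups.

A \emph{maximal nested set} $\NN$ is a family of $n$ connected subsets of $S$ which are pairwise nested or separated. It contains $S$. Joining each $T\ne S$ to the smallest member $T^+$ that strictly contains it makes $\NN$ a tree. Each $T\neq S$ can be replaced by exactly one other connected set $T'$ to give another maximal nested set, the \emph{flip} at $T$. The sets $T$ and $T'$ are neither nested nor separated. We put $y_T=z_{T'}$.

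Let $B=\langle z_T:T\in\NN\rangle$. Each $T\in\NN$ has exactly one element lying in no smaller member. So $\rho(B)$ has eigenvectors $e_T$, $T\in\NN$, and the eigenvalue of $b=\prod z_U^{a_U}$ on $e_T$ is $q^{m_T}$, where
\begin{equation}\label{eq:slopes}
m_T=\sum_{U\supset T}a_Uk_U .
\end{equation}
Thus $B$ is full. Let $F$ be its flat. For $x\in A$, we call $xF$ a \emph{standard flat at $x$}. We describe the case $x=1$; everything carries over by conjugation.

For $T\ne S$, let $B_T$ be the subgroup given by $a_T=0$, that is, by $m_T=m_{T^+}$. The hyperplanes $(B_T)_\infty$ are the \emph{walls} of $F_\infty$. They cut it into $2^d$ \emph{orthants}.

The centralizer of $B_T$ preserves the plane $P_T$ spanned by $e_T$ and $e_{T^+}$, and it preserves each of the other lines $Ke_U$. If two of its elements have a common eigenline in $P_T$, their commutator is unipotent. So Proposition \ref{prop:faithful} gives:
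\begin{equation}\label{eq:plane}
\text{non-commuting elements of $C(B_T)$ have no common eigenline in $P_T$.}
\end{equation}
This applies in particular to $z_T$ and $y_T$.

\begin{prop}\label{prop:orthants}
The panels in the walls of a standard flat are thick, and its other panels are thin. Thus its orthants are cells.
\end{prop}

\begin{proof}
Let $F'$ be the flat of the flip at $T$. Then $F_\infty\cap F'_\infty=(B_T)_\infty$. So every panel of this wall lies in at least four Weyl cones.

Any other panel spans a hyperplane $m_T=m_U$, where $T$ and $U$ are not adjacent in the tree. Let $M_0$ have finite index in the corresponding subgroup of $B$. The Coxeter numbers increase strictly along chains. So by \eqref{eq:slopes}, this hyperplane is not the kernel of any sum $a_{T_1}+\dots+a_{T_j}$ over a chain of proper members of $\NN$. Choose $b=\prod z_U^{a_U}\in M_0$ on which all these sums are nonzero.

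Let $b_j$ be the product of the factors of $b$ indexed by the members of depth at least $j$, where $S$ has depth $0$. Let $S_j$ be the union of the members of depth $j$. For $j\ge1$, the element $b_j\in A_{S_j}$ has nonzero linking number with every reflection of $W_{S_j}$. By Proposition \ref{prop:parabolic}, its parabolic closure is $A_{S_j}$.

Let $g\in C(M_0)$ be pure. Then $g$ commutes with $b_1$. If $g$ commutes with $b_j$, it normalizes $A_{S_j}$. The pure central elements of $A_{S_j}$ are determined by their linking numbers, which $g$ preserves. So $g$ commutes with the $z_U$ of depth $j$, and hence with $b_{j+1}$. By induction $g\in C(B)$. Propositions \ref{prop:flat} and \ref{prop:fix}(3) now show that the panel is thin.
\end{proof}

\begin{prop}\label{prop:halfflats}
Let $\nu$ be a panel in a wall of a standard flat. A cell contains at most one Weyl cone with face $\nu$. Two distinct cells containing $\nu$ meet only inside that wall.
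\end{prop}

\begin{proof}
Let the wall be $(B_T)_\infty$, and let $Q$ be a sector with $\nu\subset Q_\infty\subset\KK$. By Proposition \ref{prop:translate}, a subgroup $M$ of finite index in $B_T$ acts by translations on a subsector of $Q$. The translates of this subsector form an $M$-invariant half-flat $J$, and the boundary of $J_\infty$ is the wall.

Let $J'$ be another such half-flat, and suppose that $J_\infty$ and $J'_\infty$ meet outside the wall. We may assume that $M$ preserves both. By Proposition \ref{prop:faces}, $J$ and $J'$ contain rays which are at bounded distance from each other and leave the wall. Each half-flat is at finite Hausdorff distance from the $M$-orbit of its ray. Hence $J_\infty=J'_\infty$.

Next, $J_\infty\subset\KK$. To see this, let $F^-$ be a half of $F$ bounded by a hyperplane parallel to the wall. If $J_\infty=F^-_\infty$, there is nothing to prove. Otherwise these two cones meet only in the wall. The boundaries of $J$ and $F^-$ cobound a chain in a bounded neighborhood of $B_T$, by uniform contractibility. Adding this chain to $J+F^-$ gives a tame cycle whose limit contains $J_\infty$.

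The panels of the wall are thick. Every other panel of $J_\infty$ lies in two Weyl cones of $J_\infty$. So the cell of $Q_\infty$ lies in $J_\infty$. As $J_\infty$ has only one Weyl cone with face $\nu$, both assertions follow.
\end{proof}

The next proposition produces cells which pass around a wall of a standard flat.

\begin{prop}\label{prop:detour}
Let $O$ and $O'$ be orthants of a standard flat which are adjacent across a wall. Then there are panels $\nu\subset O$ and $\nu'\subset O'$ lying in a second wall, and two distinct cells each of which contains both $\nu$ and $\nu'$.
\end{prop}

\begin{proof}
Let the first wall be $(B_T)_\infty$. Since $n\ge3$, the edge $\{T,T^+\}$ of the tree meets another edge $\{U,U^+\}$. Let $Y$ be the vertex of the first edge which is not on the second.

On the plane $P_U$, the element $z_U$ has eigenvalues $1$ and $q^a$, and $y_U$ has eigenvalues $1$ and $q^b$, where $a,b>0$. Let $\kappa\in\R(q)$ be the trace of the product of the projections onto the $q^a$-eigenline and the $q^b$-eigenline. By \eqref{eq:plane}, $\kappa\ne0,1$. The element $g=z_U^Ny_U^N$ has determinant $q^{N(a+b)}$ on $P_U$, and trace
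\[
\kappa\,(1+q^{N(a+b)})+(1-\kappa)(q^{Na}+q^{Nb}).
\]
Fix a large $N$. The two eigenvalues of $g$ on $P_U$ then have different degrees, so $B'=\langle B_U,g\rangle$ is full. After clearing the denominator of $\kappa$, the trace has nonzero terms in at least three widely separated ranges of degrees. So it is not a sum of two monomials. The eigenvalues lie in $K$ by Proposition \ref{prop:flat}, so no power of either of them is a monomial.

Let $F'$ be the flat of $B'$. Let $m'$ and $m''$ be the slopes of $B'$ on $P_U$. The hyperplane $m'=m''$ of $F'_\infty$ is the wall $(B_U)_\infty$.

We claim that the panels in the hyperplane $m'=m_Y$ are thin. Let $M_0$ have finite index in the corresponding subgroup of $B'$. It contains elements with a nonzero exponent of $g$. The character of $B'$ on $e_Y$ takes monomial values, while the character with slope $m'$ does not on these elements. Any other two characters have different degrees on $M_0$. So $\rho(C(M_0))$ is diagonal. By Proposition \ref{prop:faithful}, $C(M_0)$ commutes with $B'$. The claim follows from Proposition \ref{prop:fix}(3). The same holds for $m''=m_Y$.

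Take a generic point of $O\cap(B_T)_\infty\cap(B_U)_\infty$. There $m'=m''=m_Y$, and no other slopes coincide. Six Weyl cones of $F'_\infty$ surround this point. Two of the six panels between them lie in $(B_U)_\infty$, and these are panels $\nu\subset O$ and $\nu'\subset O'$. The other four are thin. So the three Weyl cones on either side of the wall lie in one cell, which contains $\nu$ and $\nu'$. The two cells are distinct by Proposition \ref{prop:halfflats}.
\end{proof}

\section{Persistence of standard flats}\label{sec:persist}

We show next that the image of a standard flat cannot follow a standard flat for a long time and then leave it.

\begin{prop}\label{prop:persist}
Let $h$ be a quasi-isometry of $X$, and let $F_1$ and $F$ be standard flats. Suppose that $h_\infty$ maps some orthant of $F_1$ onto an orthant of $F$. Then it maps all orthants of $F_1$ onto orthants of $F$, facets onto facets, and coordinate lines onto coordinate lines. Moreover, $h_*F_1=F$.
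\end{prop}

\begin{proof}
We use two observations.
\begin{itemize}
\item[(a)] A cell containing panels from two different walls of $F$ is an orthant of $F$. Indeed, it is virtually fixed by the group of $F$, by Proposition \ref{prop:fix}.
\item[(b)] In the image under $h_\infty$ of a panel or a facet, the points interior to panels are dense. This holds for reasons of dimension.
\end{itemize}

Suppose that $h_\infty(O_1)=O$. Let $\phi$ be a facet of $O_1$, and let $O_1'$ be the orthant of $F_1$ across $\phi$. Then $h_\infty(\phi)$ lies in the two distinct cells $O$ and $h_\infty(O_1')$. A panel common to these cells is not thin, so it lies in a facet of $O$. If such panels occurred in two facets, then $h_\infty(O_1')$ would be an orthant by (a). This is impossible, since distinct orthants share at most one facet. By (b), $h_\infty(\phi)$ lies in a single facet of $O$. The same applies to $h_\infty^{-1}$. So $h_\infty$ matches the facets of $O_1$ with those of $O$.

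Apply Proposition \ref{prop:detour} to $O_1$ and $O_1'$. We obtain panels $\nu\subset O_1$ and $\nu'\subset O'_1$, and two cells containing both. The panel $\nu$ lies in a facet other than $\phi$. So $h_\infty(\nu)$ lies in a wall $\omega$ of $F$ different from the wall containing $h_\infty(\phi)$.

By (b), the images of the two cells share a panel of $\omega$. By Proposition \ref{prop:halfflats}, they meet only inside $\omega$. Hence $h_\infty(\nu')\subset\omega$. Thus the cell $h_\infty(O_1')$ contains panels from two different walls of $F$. By (a), it is an orthant of $F$.

By induction, all $2^d$ orthants of $F_1$ go to orthants of $F$, with their facets. Coordinate rays are intersections of facets, and two of them are opposite exactly when no orthant contains both. So coordinate lines go to coordinate lines.

Finally, $(h_*F_1)_\infty=F_\infty$. By Propositions \ref{prop:sectors} and \ref{prop:faces}, $h_*F_1$ lies within bounded distance of $F$. It equals $F$ by Proposition \ref{prop:cycles}(2).
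\end{proof}

\begin{prop}\label{prop:isolated}
Suppose that $L$-quasi-isometries $h_i$ converge pointwise to a map at bounded distance from the identity. Let $F$ be a standard flat. Then $h_{i*}F=F$ for all large $i$.
\end{prop}

\begin{proof}
The cycles $h_{i*}F$ converge to $F$. If $h_{i*}F$ contains $F$, then it equals $F$, by Proposition \ref{prop:cycles}(2). So suppose that, for infinitely many $i$, some chamber of $F$ is missing from $h_{i*}F$. Let $a_i$ be a missing chamber nearest to a fixed origin, in the Euclidean metric of $F$. Then $a_i$ tends to infinity, and it is at bounded distance from $h_i(F)$.

Compose $h_i$ on both sides with elements of the group of $F$, so as to bring $a_i$ and its approximate preimage into a fixed bounded set. Pass to a limit. We obtain a quasi-isometry $g$ such that $g_*F$ contains a half-space of $F$ but misses a chamber of $F$.

A half-space contains a sector. So $g_\infty(F_\infty)$ contains a Weyl cone of $F_\infty$. By Propositions \ref{prop:cells} and \ref{prop:orthants}, $g_\infty$ maps an orthant of $F$ onto an orthant of $F$. Then $g_*F=F$ by Proposition \ref{prop:persist}, a contradiction.
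\end{proof}

\section{Five-holed spheres}\label{sec:curves}

The aim of this section is to show that a quasi-isometry which preserves finitely many suitable standard flats preserves all of them. We fix a quasi-isometry $h$ of $X$.

For $x\in A$, the \emph{curves at $x$} are the elements $xz_Tx^{-1}$, where $T\subsetneq S$ is connected. Those with $|T|=1$ are the \emph{twists at $x$}. A curve $v$ determines a line $v_\infty=\langle v\rangle_\infty$. This is a coordinate line in each standard flat having $v$ among its generators. We call $v$ \emph{fixed} if $h_\infty(v_\infty)=v_\infty$. We call $x$ \emph{fixed} if all the curves at $x$ are fixed.

Let $u$ be a fixed curve of a standard flat. The image of each orthant of that flat contains a ray of $u_\infty$. By Proposition \ref{prop:fix}(1), this image is virtually fixed by $u$. We draw two consequences.

First, suppose that all the curves of a standard flat $F$ are fixed. Then $h_*F=F$, by Propositions \ref{prop:fix}(2) and \ref{prop:persist}.

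Second, let $u_1,\dots,u_m$ be fixed curves, each of which shares a standard flat with a curve $v$. Using Propositions \ref{prop:parabolic}(3) and \ref{prop:faces}, we get
\begin{equation}\label{eq:common}
h_\infty(v_\infty)\subset C(u_1,\dots,u_m)_\infty .
\end{equation}

\begin{prop}\label{prop:twists}
The element $x$ is fixed if all the twists at $x$ are fixed. It is also fixed if $h_*F=F$ for every standard flat $F$ at $x$.
\end{prop}

\begin{proof}
We may take $x=1$. Suppose that the twists are fixed. We show that $z_T$ is fixed by descending induction on $k=|T|$. Choose a chain of connected sets $T_1\subset\dots\subset T_n=S$ with $T_k=T$. Let $B$ be the group of this nested set, and put $y_j=y_{T_j}$.

For $j>k$, the flip of $T_j$ either is a single generator or strictly contains $T$. So we may apply \eqref{eq:common} to the twists of $T$ together with the $z_{T_j}$ and $y_j$ for $k<j<n$. The common centralizer of these curves commutes with $A_T$. Hence it commutes with $B$, and with $y_j$ for all $j\ne k$. An element of $B$ which commutes with $y_j$ lies in $B_{T_j}$. So this centralizer is virtually $\langle z_T,z_S\rangle$, and $z_T$ is fixed.

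For the second assertion, let $v$ be a curve at $1$. By Proposition \ref{prop:persist}, $h_\infty(v_\infty)$ is a coordinate line in every standard flat at $1$ containing $v$. Any other coordinate line of such a flat is removed by a flip. So $v$ is fixed.
\end{proof}

Let $T$ be connected with $|T|=3$, and let $x\in A$. By a \emph{curve of $(x,T)$} we mean an element $xgz_Ug^{-1}x^{-1}$ with $g\in A_T$ and $U\subsetneq T$ connected. Two distinct commuting curves which can be written in this way with the same $g$ form an \emph{edge}.

\begin{prop}\label{prop:rule}
Suppose that $x$ is fixed. Let $\{u,v\}$ and $\{w,v\}$ be edges of $(x,T)$, where $u$ and $w$ are fixed and do not commute. Then $v$ is fixed.
\end{prop}

\begin{proof}
Choose a chain of connected sets $T=T_3\subset\dots\subset T_n=S$, and let $D$ be generated by the $xz_{T_j}x^{-1}$. Then $B=\langle D,u,v\rangle$ is the group of a standard flat $F$, and so is $\langle D,w,v\rangle$. Since $x$ is fixed, Proposition \ref{prop:persist}, applied to a standard flat at $x$ containing this chain, shows that $h_\infty$ preserves $D_\infty$.

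We claim that $C(D,u,w)$ is virtually $\langle D,v\rangle$. The planes belonging to the walls $\langle D,u\rangle$ and $\langle D,v\rangle$ of $F$ are spanned by eigenvectors $e_1,e_2$ and $e_2,e_3$ of $B$, respectively. An element $g\in C(D,u,w)$ is diagonal except for a block on $e_1,e_2$. The element $w$ is diagonal except for a block on $e_2,e_3$, and both off-diagonal entries of this block are nonzero by \eqref{eq:plane}. Comparing the $(1,3)$ and $(3,1)$ entries of $gw$ and $wg$ shows that $g$ is diagonal. By \eqref{eq:plane} again, $g$ commutes with $v$. So $g\in C(B)$. An element of $B$ which commutes with $w$ lies in $\langle D,v\rangle$, and the claim follows.

Let $p\ne0$ be a point of $h_\infty(v_\infty)$. By \eqref{eq:common}, $p\in\langle D,v\rangle_\infty$. Also $p\notin D_\infty$. Let $O$ be an orthant of $F$ with $p\in h_\infty(O)$. This cell is virtually fixed by $D$ and by $u$. It contains the face of $F_\infty$ which carries $p$. So it is also virtually fixed by an element of $\langle D,v\rangle$ with a nonzero exponent of $v$. It is therefore an orthant of $F$.

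By Proposition \ref{prop:persist}, $h_\infty$ permutes the coordinate lines of $F$. It fixes all of them other than $v_\infty$, so it fixes $v_\infty$.
\end{proof}

\begin{prop}\label{prop:sphere}
Let $T$ be of type $A_3$ or $B_3$, and let $s,t\in T$ satisfy $sts=tst$ with $s\neq t$. Suppose that $x$ is fixed and that the twist $xst^2s^{-1}x^{-1}$ is fixed. Then all the curves of $(x,T)$ are fixed.
\end{prop}

\begin{proof}
Modulo its center, $A_T$ is the subgroup of the mapping class group of the five-punctured sphere which fixes one puncture (type $A_3$) or two punctures (type $B_3$); see \cite{cc}. The curves of $(x,T)$ correspond bijectively to the essential curves of this surface, as powers of Dehn twists. Every pair of disjoint curves is an edge, by the change of coordinates principle. Let $\mathcal Y$ be the set of fixed curves. By Proposition \ref{prop:rule}, a curve disjoint from two distinct members of $\mathcal Y$ belongs to $\mathcal Y$.

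The curves disjoint from a curve $v$ are the vertices of a Farey graph $\Lk(v)$, in which neighbors intersect twice. Let $a\in\Lk(v)$. The neighbors of $v$ in $\Lk(a)$ form a single orbit of the half twist about $v$. We call this orbit the \emph{fan} over $a$.

Let $w$ be in the fan over $a$, and let $b$ be a neighbor of $a$ in $\Lk(v)$. There is a unique curve $w'$ disjoint from $w$ and $b$, and it lies in the fan over $b$. If $w$ and $b$ are in $\mathcal Y$, then so is $w'$.

Carrying $w$ in this way around a triangle of $\Lk(v)$ changes it by a half twist about $v$. To see this, represent each curve by an arc joining two punctures. Take $v$ to be a small diameter at the origin, with the other three punctures at angles $0$, $2\pi/3$ and $4\pi/3$, and let the triangle join these three punctures around the outside. The members of the fans are spokes from these punctures to the ends of $v$. Each step turns the outer end of the spoke by $2\pi/3$ and its inner end by $\pi$. After three steps, the net twisting is $\pi$.

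Call a pair $(v,a)$ of disjoint curves of $\mathcal Y$ \emph{good} if $\mathcal Y$ contains a triangle of $\Lk(v)$ at $a$ and a member of the fan over $a$. In that case we may go around the triangle in both directions, so $\mathcal Y$ contains the whole fan over $a$. Hence $(a,v)$ is good. By symmetry, $\mathcal Y$ then contains every neighbor $b$ of $a$ in $\Lk(v)$, and each such pair $(v,b)$ is good.

The Farey graphs and the curve graph are connected. So one good pair makes all pairs good. By hypothesis, $v=xz_{\{s,t\}}x^{-1}$ and $a=xs^2x^{-1}$ form a good pair.
\end{proof}

\begin{prop}\label{prop:spread}
Suppose that $A$ is not of type $H_3$. There is a finite set $\mathcal F$ of standard flats such that, if $h_*F=F$ for all $F\in\mathcal F$, then $h_*F=F$ for all standard flats $F$.
\end{prop}

\begin{proof}
It suffices to show that every $x\in A$ is fixed. By Proposition \ref{prop:twists}, we may choose $\mathcal F$ so that any prescribed finite set of elements is fixed.

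Suppose first that $A$ is not of type $H_4$. Then every connected set of three generators is of type $A_3$ or $B_3$. Call $x$ \emph{solid} if, for each edge $\{t,u\}$ of the Coxeter graph, all the twists at all the elements of $xA_{\{t,u\}}$ which belong to $t$ or $u$ are fixed. A solid element is fixed, by Proposition \ref{prop:twists}. If $1$ and the elements of $S$ are fixed, then $1$ is solid, by Proposition \ref{prop:sphere}.

Let $x$ be solid and $s\in S$. By Proposition \ref{prop:sphere}, all the curves of $(x,T)$ are fixed for every connected $T$ of size three. Consider an edge $\{t,u\}$. If $s\in\{t,u\}$, or if $s$ commutes with $t$ and $u$, then this edge imposes the same condition on $xs^{\pm1}$ as on $x$. Otherwise $T=\{s,t,u\}$ is connected, and the twists in question are curves of $(x,T)$. So $xs^{\pm1}$ is solid. Thus every element is solid.

Now let $A$ be of type $H_4$, with generators $s_1,\dots,s_4$ along the graph and with label $5$ between $s_1$ and $s_2$. Put $T=\{s_2,s_3,s_4\}$ and $\Delta=s_1s_2s_1s_2s_1$. We refer to $xs_i^2x^{-1}$ as the $i$-th twist at $x$. Call $x$ \emph{good} if $x$ is fixed and all the curves of $(x,T)$ are fixed. We need three facts.
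\begin{itemize}
\item[(i)] \emph{If $x$ is good, so is every element of $xA_T$.} Only the first twist at $xs_2^{\pm1}$ needs attention. It forms edges with $xz_{\{s_1,s_2\}}x^{-1}$ and with the third twist at $xs_2^{\pm1}$. So it is fixed by Proposition \ref{prop:rule}, applied to $\{s_1,s_2,s_3\}$.
\item[(ii)] \emph{If $x$ is good and the second twist at $xs_1^j$ is fixed, then $xs_1^j$ is good.} This follows from Proposition \ref{prop:twists} and from Proposition \ref{prop:sphere} with $\{s,t\}=\{s_3,s_4\}$, since $s_1$ commutes with $s_3$ and $s_4$.
\item[(iii)] \emph{If $x$ and $x\Delta^{\epsilon}$ are good, where $\epsilon=\pm1$, then $xs_1^j$ is good for all $j$.} The second twist at $xs_1^j$ is the first twist at $x\Delta^{\epsilon}s_2^j$. So this follows from (i) and (ii).
\end{itemize}

Call $x$ \emph{complete} if $xs_1^j$ is good for all $j$. If $1$, $s_3$, $\Delta$ and $\Delta s_3$ are fixed, then $1$ is complete, by Proposition \ref{prop:sphere} and (iii).

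Let $x$ be complete. Clearly $xs_1^{\pm1}$ is complete, and by (i) so are $xs_3^{\pm1}$ and $xs_4^{\pm1}$. Put $x'=xs_2^{-\epsilon}$. By (i), $x'$ and $xs_1^\epsilon s_2^\epsilon$ are good. By the braid relation of length five, the second twist at $xs_1^\epsilon s_2^\epsilon s_1^\epsilon$ is the first twist at $x'$. So $xs_1^\epsilon s_2^\epsilon s_1^\epsilon$ is good by (ii). By (i), so is $xs_1^\epsilon s_2^\epsilon s_1^\epsilon s_2^\epsilon=x'\Delta^\epsilon$. By (iii), $x'$ is complete. Thus every element is complete.
\end{proof}

\begin{rem}\label{rem:h3}
Everything before Proposition \ref{prop:spread} is valid in type $H_3$. That group has no parabolic subgroup of type $A_3$ or $B_3$, and we do not know whether Proposition \ref{prop:spread} holds for it. This is the only step missing from Theorem \ref{thm:main} in that type.
\end{rem}

\section{Quasi-isometries}

We can now prove the theorems of the introduction. We assume that $A$ is not of type $H_3$.

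An element of $\bar A$ with bounded displacement on $X$ has finitely many conjugates. It therefore commutes with a power of each generator, and is trivial by Proposition \ref{prop:parabolic}(3). So we may regard $\bar A$ as a subgroup of $\QI(X)$.

\begin{thm}\label{thm:finite}
For each $L$, the $L$-quasi-isometries of $X$ lie in finitely many cosets $\bar Ah$ of $\bar A$ in $\QI(X)$. If an $L$-quasi-isometry is at finite distance from an element of $\bar A$, then this distance is bounded in terms of $L$.
\end{thm}

\begin{proof}
An element lying in the groups of all the standard flats at $1$ commutes with every $y_T$, and so is central. Hence the $R$-neighborhoods of the standard flats at $x$ intersect within bounded distance of $x$, with a bound depending only on $R$.

Suppose that an $L$-quasi-isometry $h$ satisfies $h_*F=F$ for all standard flats $F$. By Proposition \ref{prop:cycles}(1), $h(x)$ is uniformly close to each standard flat at $x$. So $h$ is within a distance of the identity which depends only on $L$. This proves the second assertion.

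Suppose that $L$-quasi-isometries $h_i$ lie in distinct cosets. Composing with elements of $\bar A$, we may assume that they move a base vertex a bounded distance. We may then assume that they converge pointwise to a quasi-isometry $h$. Let $\bar h$ be a quasi-inverse of $h$. By Propositions \ref{prop:isolated} and \ref{prop:spread}, $\bar hh_i$ preserves every standard flat when $i$ is large. So $h_i=h$ in $\QI(X)$ for all large $i$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Regard $f$ as a map to $X$, with quasi-inverse $\bar f$. The maps $f\circ g\circ\bar f$, for $g\in G$, are $L$-quasi-isometries for a single $L$. They define a homomorphism $\theta:G\to\QI(X)$. By Theorem \ref{thm:finite}, $G_0=\theta^{-1}(\bar A)$ has finite index in $G$. By the same theorem, $f(g)$ is uniformly close to $\theta(g)f(1)$ for $g\in G_0$. So $\theta$ is at bounded distance from $f$ on $G_0$. Since $f$ is a quasi-isometry, $\theta|_{G_0}$ has finite kernel and image of finite index.
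\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:center}]
The subgroup $\ker\ell\times Z$ has finite index in $A$. So $A$ is quasi-isometric to $X\times\R$, with the cosets of $Z$ corresponding to the vertical lines. The top-dimensional locally finite cycles of $X\times\R$ are the products $\Sigma\times\R$, and Proposition \ref{prop:cycles}(1) holds for them by the same proof.

The vertical line over $x$ is, uniformly, the coarse intersection of the sets $F\times\R$, where $F$ ranges over the standard flats at $x$. A quasi-isometry of $X\times\R$ takes each of these sets uniformly close to a union of vertical lines. So it takes vertical lines uniformly close to vertical lines, and induces a quasi-isometry of $X$ with controlled constants.

Let $G$ be quasi-isometric to $A$. We obtain a homomorphism $\theta:G\to\QI(X)$ with uniform constants. By Theorem \ref{thm:finite}, $G_0=\theta^{-1}(\bar A)$ has finite index in $G$, and $\theta(G_0)$ acts coboundedly on $X$. The kernel of $\theta$ moves a vertical line a bounded distance. The elements of $G_0$ which keep a base point near that line have finitely many images under $\theta$. So the kernel quasi-acts properly and coboundedly on a line, and is two-ended.

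Now let $G=A'$ be an irreducible Artin group of spherical type. The kernel is then infinite cyclic, and it is central in a subgroup of finite index. Cumplido and Paris \cite{cup} show that the center of such a subgroup lies in the center of $A'$. They also show that $A$ and $A'$ are commensurable if their central quotients are. So $A'$ is commensurable with $A$.

It remains to consider two groups neither of which is covered by Theorem \ref{thm:main}. The rank is the cohomological dimension, so it is a quasi-isometry invariant \cite{ge}. The two groups are therefore isomorphic or both of rank two. In the latter case they are commensurable \cite{cup}.
\end{proof}

\end{document}
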